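\documentclass[12pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\D{\partial}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\eps{\epsilon}
\def\cN{{\mathcal N}}
\def\cS{{\mathcal S}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\re{\operatorname{Re}}

\begin{document}

\title[Almost-sharp SQG fronts without analyticity]{Almost-sharp fronts for the surface quasi-geostrophic equation without analyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An almost-sharp front is a smooth solution of the surface quasi-geostrophic (SQG) equation which passes between two constant values across a layer of thickness $\delta$. Fefferman and Rodrigo constructed such solutions, with a lifespan independent of $\delta$, in a real analytic class. Using the null structure of the sharp front equation, we obtain a uniform lifespan for monotone layers under bounds on finitely many derivatives. Layers of nearly constant thickness persist as long as the limiting front is smooth and embedded, and their thickness is inversely proportional to its length. Without monotonicity, we show that the uniform bounds fail even in $C^\infty$.
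\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The surface quasi-geostrophic (SQG) equation is the active scalar equation
\begin{equation}\label{SQG}
\theta_t+u\cdot\nabla\theta=0,\qquad u=g*\nabla^\perp\theta,
\end{equation}
where $\nabla^\perp=(-\D_2,\D_1)$ and $g$ is the kernel of $2\pi(-\Delta)^{-1/2}$. We work either on $\R^2$, where $g(p)=|p|^{-1}$, or on the cylinder $\T\times\R$ with $\T=\R/\Z$, where
\[
g(p)=|p|^{-1}+\sum_{n\neq0}\big(|p+(n,0)|^{-1}-|n|^{-1}\big).
\]
The equation describes the temperature on the boundary of a rotating stratified fluid. It is also a model for the three dimensional Euler equation, in which $\nabla^\perp\theta$ stands for the vorticity \cite{CMT}.

A sharp front is a weak solution $\theta=1_{\Omega(t)}$. We parametrize $\D\Omega(t)$ by $z(t,x)$, $x\in\T$, with $\Omega(t)$ on the left. In the plane $\Omega(t)$ is bounded, and on the cylinder it is the region above a curve which winds around once. With $p\times q=p_1q_2-p_2q_1$, the curve moves according to
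\begin{equation}\label{front}
z_x\times z_t=-\int_\T g\big(z(x)-z(x+h)\big)\,z_x(x)\times z_x(x+h)\,dh .
\end{equation}
Local solutions of \eqref{front} were constructed by Rodrigo \cite{Rod} for smooth periodic graphs, and by Gancedo \cite{Gan} for closed curves in $H^3$. The regularity was lowered to $H^s$, $s>2$, by Gancedo-Nguyen-Patel \cite{GNP}, and to $H^2$ by Chen-Sun \cite{CS}. For graphs over the line, local and global results are due to Hunter-Shu-Zhang \cite{HSZ} and Ai-Avadanei \cite{AA}.

\

In the analogy with the Euler equation, a sharp front is a vortex filament. A thin vortex tube corresponds to an \emph{almost-sharp front}, a smooth solution which passes from $0$ to $1$ within a distance $O(\delta)$ of a curve, with $|\nabla\theta|\lesssim\delta^{-1}$. The lifespan given by the classical theory shrinks to zero with $\delta$, and the velocity in the layer grows like $\log(1/\delta)$. The basic question is whether almost-sharp fronts exist for a time independent of $\delta$.

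These solutions were introduced by C\'ordoba-Fefferman-Rodrigo \cite{CFR}, who showed that as long as they exist, they obey \eqref{front} up to a small error. Fefferman-Luli-Rodrigo \cite{FLR} found a distinguished curve in the layer, the spine, for which the error is smaller. Fefferman-Rodrigo derived a formal limit equation for the interior of the layer in \cite{FR1}, and in \cite{FR2} obtained a lifespan independent of $\delta$ in a real analytic class. To our knowledge, the question has remained open outside that class. For velocities more singular than that of SQG, the asymptotic equations were studied by Khor-Rodrigo \cite{KR}. For less singular velocities, Jeon-Zlato\v s \cite{JZ} developed a local theory based on the regularity of level sets, which does not include \eqref{SQG}.

\

This article answers the question without analyticity. We prove that
\begin{itemize}
\item monotone almost-sharp fronts have a uniform lifespan, which depends on only finitely many derivatives of the data;
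\item every smooth sharp front is a limit of almost-sharp fronts on each compact interval of its existence, with an explicit asymptotic profile; and
\item the uniform bounds are false for a suitable non-monotone profile.
\end{itemize}

\subsection{Main results}

Fix a solution $z\in C^\infty([0,T]\times\T)$ of \eqref{front} such that each $z(t,\cdot)$ is an embedding. Neither $z$ nor $T$ is assumed to be small. Since \eqref{front} is invariant under reparametrization, we may assume that $|z_x|=\ell(t)$, the length of the curve. Let $\mathbf t=z_x/\ell$ and $\mathbf n=\mathbf t^\perp$, and define the curvature by $\mathbf t_x=\ell\kappa\mathbf n$. Let $d(t,p)$ be the signed distance to the curve, positive in $\Omega(t)$. We use the coordinates
\begin{equation}\label{coord}
X(t,x,y)=z+d\,\mathbf n,\qquad y=\ell\big(d-\tfrac12\kappa d^2\big).
\end{equation}
For some $y_0>0$, these are smooth coordinates on the collar $|y|\le2y_0$, and $X_x\times X_y=1$.

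A \emph{profile} is a function $\Theta\in C^\infty(\R)$ which equals $0$ on $(-\infty,-1]$ and $1$ on $[1,\infty)$, and is centered so that $\int a\,\Theta'(a)\,da=0$. It is \emph{monotone} if $\Theta'\ge0$. We set $I=[-1,1]$ and $d\mu=\Theta'(a)\,da$.

We call $\theta$ a \emph{$\delta$-layer} around $z(t)$ if
\[
\theta\big(X(t,x,\delta\phi_a(x))\big)=\Theta(a),\qquad (a,x)\in I\times\T,
\]
for some $\phi\in C^\infty(I\times\T)$ with $\D_a\phi>0$, and $\theta$ is extended continuously by $0$ and $1$ on the two sides of this region. We call $\phi$ the \emph{level function}. For a monotone profile, we measure its distance from the level function $\phi^0_a=a$ by
\[
\cN(\phi)=\Big(\int\|\phi_a-a\|_{H^8(\T)}^2\,d\mu(a)\Big)^{\frac12}+\sup_{a\in I}\|\phi_a-a\|_{C^6(\T)}+\sup_{a\in I}\|\log\D_a\phi_a\|_{C^4(\T)} .
\]

\begin{theorem}\label{t:local}
Let $\Theta$ be a monotone profile and $R>0$. There are $T_0\in(0,T]$ and $\delta_0,C>0$ with the following property. Let $\delta\le\delta_0$, and let $\theta_0$ be a $\delta$-layer around $z(0)$ with $\cN(\phi(0))\le R$. Then the solution of \eqref{SQG} is smooth on $[0,T_0]$, and $\theta(t)$ is a $\delta$-layer around $z(t)$ with $\cN(\phi(t))\le C$. In particular,
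\begin{equation}\label{ASF}
\theta=1_{\Omega(t)}\ \text{ where }|d|\ge C\delta,\qquad |\nabla\theta|\le C\delta^{-1},\qquad|\D_x(\theta\circ X)|\le C .
\end{equation}
\end{theorem}

If the initial thickness is nearly constant along the curve, we can follow the front over the whole interval.

\begin{theorem}\label{t:long}
Let $\Theta$ be a monotone profile. There are $c,\delta_0,C>0$ such that if $\delta\le\delta_0$ and $\cN(\phi(0))\le c$, then the conclusions of Theorem~\ref{t:local} hold on $[0,T]$, and
\begin{equation}\label{long}
\sup_{[0,T]}\cN(\phi(t))\le C\Big(\cN(\phi(0))+\frac1{\log(1/\delta)}\Big).
\end{equation}
In particular, let $\theta^\delta(t,p)=\Theta\big(\ell(t)d(t,p)/\delta\big)$. Then the solution with initial data $\theta^\delta(0)$ is smooth on $[0,T]$, and on this interval
\begin{equation}\label{profile}
\|\theta-\theta^\delta\|_{L^\infty}+\delta\|\nabla(\theta-\theta^\delta)\|_{L^\infty}\le\frac C{\log(1/\delta)} .
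\end{equation}
\end{theorem}

\begin{remark}
By \eqref{profile}, $\|\nabla\theta(t)\|_{L^\infty}/\|\nabla\theta(0)\|_{L^\infty}\to\ell(t)/\ell(0)$ as $\delta\to0$. Thus the layer responds only to the total length of the front. The centering of a monotone profile is no restriction in Theorem~\ref{t:local}, since the level curves can be relabeled.
\end{remark}

The last result shows that analyticity and monotonicity cannot both be dropped.

\begin{theorem}\label{t:unstable}
Consider the steady front $z=(x,0)$ on the cylinder, for which $X$ is the identity. There are a non-monotone profile, a constant $c>0$, a sequence $\delta\to0$, and $\delta$-layers with $\phi(0)\to\phi^0$ in $C^\infty(I\times\T)$, whose evolutions are smooth up to times $t_\delta\to0$ and satisfy
\[
\|\D_1\theta(t_\delta)\|_{L^\infty}\ge c\,\delta^{-1}.
\]
Hence the last bound in \eqref{ASF} fails on every time interval independent of $\delta$.
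\end{theorem}

Our starting point is the null structure found by Ai-Avadanei \cite{AA} for a sharp front given by a graph $\varphi$. They showed that the nonlinearity agrees with the resonance function of the dispersion relation $\xi\log|\xi|$, up to an operator whose $x$ derivative is bounded on $L^2$. Its logarithmically singular part can therefore be removed by a normal form. This normal form is a linearized change of variable, with Jacobian $\sqrt{1+\varphi_x^2}$.

For a layer, the same logarithm appears as a factor $\log(1/\delta)$ in the energy estimates. We perform the change of variable exactly, and extend it off the front as the area preserving map \eqref{coord}. The null structure then persists for the interaction of two \emph{different} level curves. The singular part of the interaction kernel is independent of $x$, and the rest is dominated by a Poisson kernel (Lemma~\ref{l:null}). What is left of the logarithm is a rigid transport along the layer, at speed $2\ell^{-1}\log(1/\delta)$. This transport makes the straining by the front nonresonant, and a second normal form gives the gain in \eqref{long}.

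Several other ingredients have precedents. The constant speed parametrization was used for \eqref{front} in \cite{Gan}, and tubular coordinates around such a curve appear in \cite{KR}. The fast transport, and its cancellation upon averaging across the layer, were observed in \cite{FR1,FR2}. Our centering condition is the spine condition of \cite{FLR}. Monotonicity provides a positive symmetrizer, as Rayleigh's condition does for the hydrostatic Euler equations in the work of Brenier \cite{Bre}, who also took level curves as unknowns, and of Masmoudi-Wong \cite{MW}. The second normal form is an instance of fast averaging, as in Schochet \cite{Sch}. Theorem~\ref{t:unstable} combines the shear instability of two fronts with opposite jumps (see \cite{HSZ2}) with the method of Grenier \cite{Gre}.

\subsection{Outline of the paper}

Section~\ref{s:notation} sets up a calculus for kernels evaluated on pairs of level curves. In Section~\ref{s:null}, we derive the equation for the level function and exhibit its null structure.

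In Section~\ref{s:reduction}, we show that the derivatives of the level function solve a common linear equation, with an explicit source and perturbative errors. This linear flow is estimated in Section~\ref{s:linear}. In Section~\ref{s:higher}, we remove the source by a normal form and close the estimate for $\cN$.

Theorems~\ref{t:local} and \ref{t:long} are proved in Section~\ref{s:existence}, and Theorem~\ref{t:unstable} in Section~\ref{s:instability}.

\section{Notations and kernel estimates}\label{s:notation}

\subsection{Smooth solutions}

We use the local theory and the continuation criterion of Constantin-Majda-Tabak \cite{CMT}.

\begin{theorem}\label{t:CMT}
For $\theta_0\in C_c^\infty(\R^2)$, equation \eqref{SQG} has a unique solution which is continuous in time with values in every $H^m$, on a maximal interval $[0,T^*)$. If $T^*<\infty$, then $\int_0^{T^*}\|\nabla\theta\|_{L^\infty}\,dt=\infty$.
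\end{theorem}

The same holds on the cylinder for smooth data which are constant near each end, after subtracting a steady solution $\theta_*(p_2)$ with the same end values. Indeed, the velocity of $\theta_*$ is a shear with bounded derivatives. The difference $\vartheta=\theta-\theta_*$ solves \eqref{SQG} with two extra linear terms, as in \eqref{pert} below. These add $C_m\|\vartheta\|_{H^m}^2$ to the $H^m$ energy inequality, and the proof is otherwise unchanged.

\subsection{Differences}

Through Section~\ref{s:existence} the profile is monotone. Thus $\mu$ is a probability measure with bounded density and mean zero. We consider level functions with
\[
\cN=\cN(\phi)\le A,
\]
and take $\delta$ small depending on $A$. Implicit constants may depend on $z$ and $\Theta$, and on $A$ where this is indicated. They never depend on $\delta$. We write
\[
w_a=\phi_a-a,\qquad\phi^s=\phi^0+sw\quad(0\le s\le1),\qquad\eps=\frac1{\log(1/\delta)},\qquad\Lambda(t)=\frac2{\eps\,\ell(t)} .
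\]
The symbol $\iint$ denotes integration over $\T\times I$ against $dh\,d\mu(b)$. In such integrals, functions with index $a$ are evaluated at $x$, and functions with index $b$ at $x+h$. We set
\[
\Delta f=f_b(x+h)-f_a(x),\qquad\bar f(x)=\int f_a(x)\,d\mu(a).
\]
Derivatives in $x$, also written $f'$ and $f^{(j)}$, are taken at fixed $h$. The norm of $L^2_\mu H^m$ is the $L^2(d\mu(a))$ norm of $\|f_a\|_{H^m}$. We will use the weights
\[
r=|h|+|a-b|,\qquad\rho=|h|+\delta|a-b|,\qquad P=1+\frac{\delta r}{\rho^2}.
\]
Note that $\delta r\le\rho\le r$, so that $\delta/\rho\le P$. Direct integration gives
\begin{equation}\label{P}
\int_\T\frac{\delta}{\rho^2}\,dh\le\frac2{|a-b|},\qquad\int_\T P\,dh\lesssim1+\big|\log|a-b|\big|,\qquad\iint P\lesssim1 .
\end{equation}
The weight $P$ and the measure $dx\,dh\,d\mu(a)\,d\mu(b)$ are invariant under the involution
\begin{equation}\label{inv}
(a,x,b,h)\mapsto(b,x+h,a,-h).
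\end{equation}
By Schur's test, $f\mapsto\iint Pf_b$ is therefore bounded on $L^2_\mu L^2$, uniformly in $\delta$.

Since $\D_aw=e^{\log\D_a\phi}-1$, we have $\|\D_aw\|_{C^4}\lesssim_A\cN$. Interpolating between the $C^4$ and $C^6$ bounds for $w_a-w_b$, we obtain
\begin{equation}\label{diff}
|\Delta w^{(j)}|\lesssim_A\cN r\quad(j\le4),\qquad|\Delta w^{(5)}|\lesssim_A\cN\big(|h|+|a-b|^{\frac12}\big).
\end{equation}
Moreover $e^{-A}\le\D_a\phi^s\le e^A$ and $|\D_x\phi^s|\le A$, so
\begin{equation}\label{chord}
|h|+\delta|\Delta\phi^s|\approx_A\rho .
\end{equation}

\subsection{Kernels}

We consider functions $k(t,x,y,h,\eta)$ with $t\in[0,T]$, $x,h\in\T$ and $|y|,|\eta|\le y_0$, which are smooth for $(h,\eta)\ne0$. We say that $k\in\cS^m$ if
\[
|\D_{t,x,y}^\alpha\D_{h,\eta}^\beta k|\lesssim_{\alpha,\beta}(|h|+|\eta|)^{m-|\beta|}\qquad\text{for all }\alpha,\beta.
\]
Smooth functions belong to $\cS^0$, and $\cS^m\cS^{m'}\subset\cS^{m+m'}$. We evaluate kernels on pairs of level curves by
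\[
k[\phi]=k(t,x,\delta\phi_a(x),h,\delta\Delta\phi).
\]
For general $k\in\cS^{-1}$, the integral $\iint k[\phi]$ has size $\log(1/\delta)$. There is no such loss in the subclass
\[
\cK=\cS^0+y\,\cS^{-1}+\eta\,\cS^{-2}\subset\cS^{-1},
\]
since $|k[\phi^0]|\lesssim P$ for $k\in\cK$. This class is preserved by $\D_t$ and $\D_x$.

The next lemma places all high derivatives on a single factor. We write
\[
S_n=\sum_{j\le\max(n,1)}\big(|w_a^{(j)}(x)|+|w_b^{(j)}(x+h)|\big).
\]

\begin{lemma}\label{l:comp}
Let $k\in\cS^m$, $0\le n\le8$ and $0\le s\le1$. Then
\begin{equation}\label{comp}
\big|\D_x^n(k[\phi^s])-(\D_x^nk)[\phi^0]\big|\lesssim_A\rho^m\sum_{j\le n}\Big(\delta|w_a^{(j)}|+\frac\delta\rho|\Delta w^{(j)}|\Big).
\end{equation}
In particular:
\begin{enumerate}
\item[a)] If $k\in\cS^{-1}$ and $\D_x^nk\in\cK$, then $|\D_x^n(k[\phi^s])|\lesssim_AP(1+S_n/r)$. For $n\le4$ the bound improves to $P$.
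\item[b)] If $k\in\cS^0$, then $|\D_x^n(k[\phi^s])|\lesssim_A1+PS_n$. For $n\le4$ the bound improves to $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the chain rule and \eqref{chord}, $\D_x^n(k[\phi^s])-(\D_x^nk)[\phi^s]$ is bounded by $\rho^m$ times a sum of nonempty products of factors
\[
\delta|w_a^{(j)}|,\qquad\delta\rho^{-1}|\Delta w^{(j)}|,\qquad j\ge1,
\]
whose orders $j$ add up to at most $n$. At most one factor has order $j\ge5$. The factors of order $j\le4$ are $O_A(1)$, by \eqref{diff} and $\delta r\le\rho$. We keep a factor of highest order and discard the others. The remaining difference $(\D_x^nk)[\phi^s]-(\D_x^nk)[\phi^0]$ is bounded by the $j=0$ term of \eqref{comp}, by integrating its derivative in $s$.

The sum in \eqref{comp} is $O(\delta S_n/\rho)$, and for $n\le4$ it is $O_A(\delta r/\rho)$. This gives a) and b).
\end{proof}

\section{The null structure and level set equation}\label{s:null}

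\subsection{The level set equation}

Let $\theta$ be a $\delta$-layer, and let $Z_a(x)=X(t,x,\delta\phi_a(x))$. Then $\theta=\int1_{\Omega_b}\,d\mu(b)$, where $\Omega_b$ is the region to the left of $Z_b$. Hence
\[
u(Z_a)=-\iint G[\phi]\,Z_b',\qquad G=g(X-X^*).
\]
Here $X$ is evaluated at $(t,x,y)$, and a star denotes evaluation at $(t,x+h,y+\eta)$. In the coordinates $(x,y)$, particles move with velocity
\begin{equation}\label{v}
v^1=(u-X_t)\times X_y,\qquad v^2=X_x\times(u-X_t).
\end{equation}
This field is divergence free, because $\nabla\cdot u=0$ and $X_x\times X_y=1$ for all $t$.

Now suppose that $\theta$ solves \eqref{SQG} and that the curves $Z_a$ move with the fluid. Then
\[
\delta\D_t\phi_a=v^2-\delta\phi_a'v^1=Z_a'\times(u-X_t).
\]
Substituting $Z_a'=X_x+\delta w_a'X_y$, and likewise for $Z_b'$, we find
\begin{equation}\label{level}
\D_tw_a=\iint\Big(-G[\phi]\Delta w'+\delta^{-1}B_0[\phi]+B_1[\phi]w_a'+B_2[\phi]w_b'+\delta B_3[\phi]w_a'w_b'\Big),
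\end{equation}
where
\begin{align*}
B_0&=-G\,X_x\times X_x^*-X_x\times X_t, & B_1&=G\,(X_x^*\times X_y-1)-X_y\times X_t,\\
B_2&=G\,(1-X_x\times X_y^*), & B_3&=-G\,X_y\times X_y^* .
\end{align*}
In this notation, the front equation \eqref{front} reads
\begin{equation}\label{front2}
\int_\T B_0(t,x,0,h,0)\,dh=0 .
\end{equation}

Differentiating $\delta\D_t\phi_a=v^2-\delta\phi_a'v^1$ in $a$ and using $\D_xv^1+\D_yv^2=0$, we also obtain
\begin{equation}\label{thick}
(\D_t-U_a\D_x)\log\D_a\phi_a=U_a',
\end{equation}
where $U_a(x)=-v^1(x,\delta\phi_a(x))$ is given by
\begin{equation}\label{U}
U=\iint G[\phi]+V,\qquad V=\iint\big(B_1[\phi]+\delta B_3[\phi]w_b'\big).
\end{equation}
For fixed $\delta$ and smooth $\phi$, all $x$ derivatives of these integrands are $O(1/\rho)$. We may therefore differentiate under the integral sign.

\subsection{Null structure}

Let $\chi$ be a smooth even cutoff, supported in $|h|<\frac14$ and equal to $1$ near $0$. We define the translation invariant kernel
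\[
G_0=\chi(h)\,(\ell^2h^2+\ell^{-2}\eta^2)^{-\frac12}.
\]
Part a) below is the counterpart for layers of the decomposition in \cite[Lemma 3.1]{AA}.

\begin{lemma}\label{l:null}
The kernels in \eqref{level} have the following properties.
\begin{enumerate}
\item[a)] $G-G_0\in y\,\cS^{-1}+\cS^0$. In particular, $G\in\cS^{-1}$ and $\D_xG\in\cK$.
\item[b)] $B_j\in\cS^0$ and $\D_hB_j\in\cK$ for $0\le j\le3$.
\item[c)] $B_0\in c(t,x)hG_0+y\,\cS^0+\cS^1+C^\infty$ with $c$ smooth, and $\D_\eta B_0\in\cK$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $X$ is injective, all the kernels are smooth away from $\xi=(h,\eta)=0$. It suffices to work near this point. There we have
\[
X^*-X=M(t,x,y,\xi)\,\xi,\qquad M=\int_0^1DX(t,x+sh,y+s\eta)\,ds,
\]
where the matrix $M$ is smooth and invertible. The function $|M(t,x,y,\xi)\zeta|^{-1}$ is smooth for $\zeta\ne0$, and homogeneous of degree $-1$ in $\zeta$. We apply Taylor's formula in $(y,\xi)$ and then set $\zeta=\xi$. As $g(p)-|p|^{-1}$ is smooth near $0$, this gives
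\[
G\in|M(t,x,0,0)\xi|^{-1}+y\,\cS^{-1}+\cS^0 .
\]
The columns of $M(t,x,0,0)$ are $\ell\mathbf t$ and $\ell^{-1}\mathbf n$, so the first term is $G_0$. This proves a).

Each $B_j$ is the sum of a smooth function and a product $Gm$, where $m$ is smooth and vanishes at $\xi=0$. We have $m\in c_1h+c_2\eta+y\,\cS^1+\cS^2$ with smooth $c_i(t,x)$, and so
\[
B_j\in(c_1h+c_2\eta)G_0+y\,\cS^0+\cS^1+C^\infty .
\]
Near $\xi=0$, the three functions
\[
\D_h(hG_0)=\ell^{-2}\eta^2G_0^3,\qquad\D_h(\eta G_0)=-\ell^2h\eta G_0^3,\qquad\D_\eta(hG_0)=-\ell^{-2}h\eta G_0^3
\]
belong to $\eta\,\cS^{-2}$. The first two give b). For $B_0$, the coefficient $c_2$ is the value of $-X_x\times X_{xy}$ at $y=0$. It vanishes, because there $X_x=\ell\mathbf t$ and $X_{xy}=-\kappa\mathbf t$. The third identity now gives c).
\end{proof}

\section{Reduction to a linear flow}\label{s:reduction}

The principal part of \eqref{level} is the linear operator
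\begin{equation}\label{L}
\begin{aligned}
(\cL f)_a&=-\iint G[\phi]\Delta f'+V_af_a'+\iint\tilde Bf_b'\\
&=U_af_a'-\iint G[\phi]f_b'+\iint\tilde Bf_b',\qquad\qquad\tilde B=B_2[\phi]+\delta B_3[\phi]w_a' .
\end{aligned}
\end{equation}
The right hand side of \eqref{level} at $w=0$ is the source
\[
F_a=\delta^{-1}\iint B_0[\phi^0].
\]

\begin{proposition}\label{p:reduction}
Let $w$ solve \eqref{level}. For $0\le n\le8$ we have
\begin{equation}\label{reduced}
\D_tw^{(n)}=\cL w^{(n)}+F^{(n)}+R_n,\qquad|R_n|\lesssim_A\iint PS_n .
\end{equation}
In particular, $\|R_n\|_{L^2_\mu L^2}\lesssim_A\cN$ for $n\le8$, and $\|R_n\|_{L^\infty(I\times\T)}\lesssim_A\cN$ for $n\le6$.
\end{proposition}

\begin{proof}
In \eqref{level} we write
\[
\delta^{-1}\iint B_0[\phi]=F_a+\int_0^1\iint\Big((\D_yB_0)[\phi^s]w_a+(\D_\eta B_0)[\phi^s]\Delta w\Big)\,ds,
\]
and then apply $\D_x^n$. For $n\ge1$, the terms which contain $w^{(n+1)}$ add up to $\cL w^{(n)}$. The other integrands are of two types.

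\

i) The kernels $G$ and $\D_\eta B_0$ contribute
\[
\D_x^i(G[\phi])\,\Delta w^{(n+1-i)}\quad(1\le i\le n),\qquad\D_x^i\big((\D_\eta B_0)[\phi^s]\big)\,\Delta w^{(n-i)}\quad(0\le i\le n).
\]
By Lemma~\ref{l:null}, part a) of Lemma~\ref{l:comp} applies to both. If $i\le4$, the kernel is $O_A(P)$ and the difference is at most $S_n$. If $i\ge5$, the difference has order at most $4$, so it is $O_A(\min(r,S_n))$ by \eqref{diff}. Its product with $P(1+S_n/r)$ is again $O_A(PS_n)$.

\

ii) Every other term is a product of $\D_x^i(k[\phi^s])$, where $k\in\cS^0$, with one or two derivatives of $w$ of order at most $n$. We use part b) of Lemma~\ref{l:comp}. If $i\le4$, the kernel is bounded. When there are two factors, their orders add up to at most $10$, so one of them is controlled by the $C^6$ norm. The term is thus $O_A(S_n)$. If $i\ge5$, all factors have order at most $4$, and the term is bounded by $(1+PS_n)\min(1,S_n)\lesssim PS_n$.

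\

For $n=0$, the expression $\cL w$ counts the $B_3$ term twice, and the extra copy has integrand $O_A(S_0)$. The norm bounds follow from \eqref{P} and Schur's test.
\end{proof}

The source $F$ describes the straining of the layer by the front, and is of size one. However, its leading part has mean zero in each of the variables $a$ and $x$.

\begin{lemma}\label{l:source}
There is a smooth function $\sigma(t,x)$, independent of $\delta$, with $\int_\T\sigma\,dx=0$ and
\[
\sup_{a\in I}\|F_a-a\sigma\|_{C^8}\lesssim\delta^{\frac12}.
\]
\end{lemma}

\begin{proof}
Let $J(t,x,y,\eta)=\int_\T B_0\,dh$. By Lemma~\ref{l:null} c), we have $B_0=chG_0+yk_0+k_1$, where $k_0$, $\D_yk_1$ and $\D_\eta k_1$ belong to $\cS^0$. The first term is odd in $h$ and does not contribute to $J$. For any $k\in\cS^0$,
\[
\int_\T|k(t,x,y,h,\eta)-k(t,x,0,h,0)|\,dh\lesssim|y|+\int_\T\min\Big(1,\frac{|\eta|}{|h|}\Big)\,dh\lesssim(|y|+|\eta|)^{\frac12}.
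\]
We apply this to the three kernels above. By \eqref{front2}, $J$ vanishes at $y=\eta=0$, and therefore
\[
J=\sigma_1(t,x)y+\sigma_2(t,x)\eta+O\big((|y|+|\eta|)^{\frac32}\big)
\]
with smooth $\sigma_1,\sigma_2$. The same argument applies to each $x$ derivative. We set $y=\delta a$ and $\eta=\delta(b-a)$, and integrate in $b$. Since $\mu$ has mean zero, we obtain the stated bound with $\sigma=\sigma_1-\sigma_2$.

Finally, $\delta F_a(x)=v^2(x,\delta a)$, where $v$ is the field \eqref{v} of the layer with level function $\phi^0$. This field is divergence free, so $\int_\T F_a\,dx$ does not depend on $a$. Comparing $a=0$ with $a=1$ and letting $\delta\to0$, we get $\int_\T\sigma\,dx=0$.
\end{proof}

\section{Energy estimates for the linear flow}\label{s:linear}

We first show that $\cL$ is skew-adjoint up to a uniformly bounded error, for the pairing defined by $\mu$. Monotonicity of the profile is what makes this pairing positive.

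\begin{proposition}\label{p:energy}
For smooth real $f$ we have
\[
\Big|\int_I\int_\T f_a\,(\cL f)_a\,dx\,d\mu(a)\Big|\lesssim_A\|f\|_{L^2_\mu L^2}^2 .
\]
\end{proposition}

\begin{proof}
We use the first line of \eqref{L}. Since $g$ is even, the involution \eqref{inv} preserves $G[\phi]$. It reverses the signs of $\Delta f$ and $\Delta f'$. Integrating in all four variables, we obtain
\[
-\int G[\phi]\,f_a\,\Delta f'=\frac12\int G[\phi]\,\Delta f\,\Delta f'=-\frac14\int\D_x(G[\phi])\,(\Delta f)^2 .
\]
By Lemmas~\ref{l:null} a) and \ref{l:comp} a), $|\D_x(G[\phi])|\lesssim_AP$, so this term is controlled by \eqref{P}.

For the second term we integrate by parts in $x$, and use $|V'|\lesssim_A1$, which follows from Lemma~\ref{l:comp} b). In the third term, $f_b'=\D_h\big(f_b(x+h)\big)$, and we integrate by parts in $h$. By Lemma~\ref{l:null} b),
\[
|\D_h(B_j[\phi])|=\big|(\D_hB_j)[\phi]+\delta w_b'(\D_\eta B_j)[\phi]\big|\lesssim_AP+\delta/\rho\lesssim P .
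\]
Hence $|\D_h\tilde B|\lesssim_AP$, and Schur's test applies.
\end{proof}

This estimate does not control individual level curves, and its weight degenerates at the edges of the layer. We complement it with a pointwise description of $\cL$, in which a loss of derivatives is allowed.

\begin{lemma}\label{l:pointwise}
Uniformly on $I\times\T$,
\[
|U-\Lambda|\lesssim_A1,\qquad\big|(\cL f)_a-\Lambda(f_a-\bar f)'-(U_a-\Lambda)f_a'\big|\lesssim_A\|f\|_{L^2_\mu H^2}.
\]
\end{lemma}

\begin{proof}
By \eqref{comp} with $n=0$ and Lemma~\ref{l:null} a), we have $|G[\phi]-G_0[\phi^0]|\lesssim_AP$. Also $\int_\T G_0\,dh=2\ell^{-1}\log(1/|\eta|)+O(1)$. Together with \eqref{P}, this gives
\begin{equation}\label{logG}
\int_\T G[\phi]\,dh=\Lambda+O_A\big(1+\big|\log|a-b|\big|\big).
\end{equation}
As $V$ is bounded, the first estimate follows.

For the second, we use the second line of \eqref{L}. The $\tilde B$ term is acceptable, since $\tilde B$ is bounded. Since $|G[\phi]|\lesssim_A|h|^{-1}$ and $|f_b'(x+h)-f_b'(x)|\le|h|^{1/2}\|f_b\|_{H^2}$, we may replace $f_b'(x+h)$ by $f_b'(x)$ in the $G$ term. By \eqref{logG} and the Cauchy-Schwarz inequality in $b$, that term is then $-\Lambda\bar f'+O_A(\|f\|_{L^2_\mu H^2})$.
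\end{proof}

For equation \eqref{thick} we also need the derivatives of $U$. We compare $U'$ with its value at $w=0$,
\[
H_a=\D_x\iint(G+B_1)[\phi^0]=\iint(\D_xG+\D_xB_1)[\phi^0].
\]
This function has mean zero in $x$. Since $\D_xG+\D_xB_1\in\cK$, all its derivatives in $(t,x)$ are bounded uniformly in $a$ and $\delta$.

\begin{lemma}\label{l:U}
We have $\sup_a\|U_a'-H_a\|_{C^4}\lesssim_A\cN$. In particular, $\sup_a\|U_a-\Lambda\|_{C^5}\lesssim_A1$.
\end{lemma}

\begin{proof}
We apply \eqref{comp} to $G+B_1\in\cS^{-1}$, with $1\le n\le5$. By \eqref{diff} and \eqref{P}, the resulting error is bounded by a constant $C_A$ times
\[
\cN\iint\Big(\frac\delta\rho+\frac{\delta|a-b|^{1/2}}{\rho^2}\Big)\lesssim\cN\Big(1+\int|a-b|^{-\frac12}\,d\mu(b)\Big)\lesssim\cN .
\]
The remaining term $\delta\iint B_3[\phi]w_b'$ in \eqref{U} is $O_A(\cN)$ in $C^5$, by Lemma~\ref{l:comp} b) and the $C^6$ bound for $w$.
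\end{proof}

\section{Higher order estimates}\label{s:higher}

We now estimate the three components of $\cN$. The sources $F$ and $H$ are not small, but both can be removed by normal form corrections of size $\eps$.

\begin{proposition}\label{p:apriori}
Let $\theta$ be a smooth solution on $[0,T_1]\subset[0,T]$, which is a $\delta$-layer whose curves $Z_a$ move with the fluid. Assume that $\cN(t)=\cN(\phi(t))\le A$ and $\delta\le\delta_0(A)$. Then
\begin{equation}\label{apriori}
\cN(t)+\eps\le C_0\big(\cN(0)+\eps\big)e^{C_At},
\end{equation}
where $C_0\ge1$ does not depend on $A$.
\end{proposition}

\begin{proof}
Let $\D_x^{-1}$ denote the mean zero antiderivative on $\T$, and define
\[
\tilde w=w+q,\qquad q_a=\Lambda^{-1}a\,\D_x^{-1}\sigma .
\]
All derivatives of $q$ in $(t,x)$ are $O(\eps)$, independently of $A$. Since $\bar q=0$, Lemma~\ref{l:pointwise} gives $\cL q^{(n)}=a\sigma^{(n)}+O_A(\eps)$. By Proposition~\ref{p:reduction} and Lemma~\ref{l:source}, we conclude that
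\begin{equation}\label{nf}
\D_t\tilde w^{(n)}=\cL\tilde w^{(n)}+R_n+O_A(\eps),\qquad0\le n\le8,
\end{equation}
with an error which is uniform on $I\times\T$.

\

a) \emph{The $H^8$ bound.} Applying Proposition~\ref{p:energy} to \eqref{nf} and summing over $n$, we obtain
\[
\|\tilde w(t)\|_{L^2_\mu H^8}\le\|\tilde w(0)\|_{L^2_\mu H^8}+C_A\int_0^t(\cN+\eps)\,dt' .
\]

b) \emph{The $C^6$ bound.} Let $f=\tilde w^{(n)}$ with $n\le6$. Then $\|f\|_{L^2_\mu H^2}\lesssim\cN+\eps$, so \eqref{nf} and Lemma~\ref{l:pointwise} give
\[
\D_tf_a=\Lambda(f_a-\bar f)'+(U_a-\Lambda)f_a'+O_A(\cN+\eps).
\]
We average in $a$. The first term on the right drops out, and $\int|f_a'|\,d\mu(a)\lesssim\cN+\eps$. Hence $\D_t\bar f=O_A(\cN+\eps)$. The product $(U_a-\Lambda)\bar f'$ obeys the same bound, and so
\[
(\D_t-U_a\D_x)(f_a-\bar f)=O_A(\cN+\eps).
\]
Integrating along characteristics for each $a\in I$, we find
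\[
\|f(t)\|_{L^\infty(I\times\T)}\le3\|f(0)\|_{L^\infty(I\times\T)}+C_A\int_0^t(\cN+\eps)\,dt' .
\]

c) \emph{The thickness bound.} Let $\lambda_a=\log\D_a\phi_a+\Lambda^{-1}\D_x^{-1}H_a$. The correction is again $O(\eps)$ with all its $(t,x)$ derivatives, independently of $A$. From \eqref{thick},
\[
(\D_t-U_a\D_x)\lambda_a=(U_a'-H_a)-\Lambda^{-1}(U_a-\Lambda)H_a+\D_t\big(\Lambda^{-1}\D_x^{-1}H_a\big).
\]
By Lemma~\ref{l:U}, the right hand side is $O_A(\cN+\eps)$ in $C^4$. For $n\le4$, the commutator $[\D_x^n,U_a\D_x]\lambda_a$ involves only derivatives of $U$, so it is also $O_A(\cN+\eps)$. Therefore
\[
\|\lambda_a(t)\|_{C^4}\le\|\lambda_a(0)\|_{C^4}+C_A\int_0^t(\cN+\eps)\,dt' .
\]

Adding the three estimates and removing the corrections, we arrive at
\[
\cN(t)+\eps\le C_0(\cN(0)+\eps)+C_A\int_0^t(\cN+\eps)\,dt' .
\]
Gr\"onwall's inequality gives \eqref{apriori}.
\end{proof}

\section{Uniform existence}\label{s:existence}

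We prove Theorems~\ref{t:local} and \ref{t:long} together. For the first, we take $A=4C_0(R+1)$, and $T_0\le T$ such that $e^{C_AT_0}\le2$. For the second, we take $A=1$ and $T_0=T$, and choose $c$ so that $C_0c\,e^{C_AT}\le\frac14$. In both cases, for small $\delta$ the right hand side of \eqref{apriori} is at most $A/2$ on $[0,T_0]$.

Let $\theta$ be the solution given by Theorem~\ref{t:CMT}, and let $\Phi_t$ be its flow. For $t<T^*$, the map
\begin{equation}\label{embed}
(a,x)\mapsto\Phi_t(Z_a(0,x))
\end{equation}
is a smooth embedding of $I\times\T$, along which $\theta=\Theta(a)$. Suppose that its curves lie in the open collar and are transversal to $X_y$. Having degree one, they are then graphs over $x$, and they define a smooth level function $\phi(t)$. We have $\D_a\phi\ne0$ because \eqref{embed} is an embedding, and $\D_a\phi>0$ by continuity in time. These conditions are open in $t$, and $\cN(\phi(t))$ is continuous while they hold.

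Let $T_1\le\min(T_0,T^*)$ be maximal such that these conditions and the bound $\cN<A$ hold on $[0,T_1)$. By Proposition~\ref{p:apriori}, $\cN\le A/2$ on this interval. In the layer,
\[
\D_y(\theta\circ X)=\frac{\Theta'(a)}{\delta\,\D_a\phi},\qquad\D_x(\theta\circ X)=-\frac{\Theta'(a)\,\phi_a'}{\D_a\phi},
\]
so \eqref{ASF} holds on $[0,T_1)$. Theorem~\ref{t:CMT} then shows that $T_1<T^*$. The curves at time $T_1$ are smooth limits of graphs with height and slope $O_A(\delta)$. They are therefore in the open collar and transversal to $X_y$, and $\cN(T_1)\le A/2$. By maximality, $T_1=T_0$. This proves Theorem~\ref{t:local} and the bound \eqref{long}.

\

It remains to prove \eqref{profile}. By \eqref{coord}, $\theta^\delta(t)$ is a $\delta$-layer with level function $a-\delta\kappa a^2/(2\ell)$, for which $\cN=O(\delta)$. By \eqref{long}, both $\theta(t)$ and $\theta^\delta(t)$ are thus layers with $\cN\lesssim\eps$.

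We compare any such layer with $\Theta(Y)$, where $Y=y/\delta$. On the range of $a\mapsto\phi_a(x)$, the layer equals $\Theta(\alpha(x,Y))$, where the inverse function $\alpha$ satisfies
\[
|\alpha-Y|+|\D_Y\alpha-1|+|\D_x\alpha|\lesssim\eps .
\]
Outside this range the layer is constant and $|Y|\ge1-O(\eps)$. Hence the layer differs from $\Theta(Y)$ by $O(\eps)$ in $C^1_{x,Y}$. Since $\delta\nabla$ is a bounded combination of $\delta\D_x$ and $\D_Y$, we obtain \eqref{profile}. \qed

\section{Instability of non-monotone layers}\label{s:instability}

We now prove Theorem~\ref{t:unstable}. On the cylinder, $\int_\T g(h,\eta)\,dh+2\log|\eta|$ is constant. The steady solution $\Theta(p_2/\delta)$ therefore has velocity $(c_\delta-W(p_2/\delta),0)$, where $c_\delta$ is a constant and
\[
W(y)=-2\int\log(4|y-b|)\,\Theta'(b)\,db .
\]
All derivatives of $W$ of positive order are bounded. We look for solutions
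\begin{equation}\label{scale}
\theta(t,p)=\Theta\Big(\frac{p_2}\delta\Big)+\vartheta\Big(\frac t\delta,\frac{p_1-c_\delta t}\delta,\frac{p_2}\delta\Big).
\end{equation}
The equation for $\vartheta(t,x,y)$ does not contain $\delta$:
\begin{equation}\label{pert}
\vartheta_t=L\vartheta-u[\vartheta]\cdot\nabla\vartheta,\qquad L\vartheta=W\vartheta_x-\Theta'u_2[\vartheta],\qquad u[\vartheta]=2\pi\nabla^\perp|D|^{-1}\vartheta .
\end{equation}
On functions $e^{ikx}f(y)$, the operator $L$ acts by $L_0=0$ and, for $k\ne0$,
\[
L_kf=ik\big(Wf-\Theta'\,g_k*f\big),\qquad g_k(y)=2K_0(|ky|),
\]
where $K_0$ is the modified Bessel function.

Suppose that $L_kf=\zeta f$ with $f\in L^2$ and $\re\zeta>0$. Then
\begin{equation}\label{eigen}
f=\Theta'v,\qquad v=ik(ikW-\zeta)^{-1}g_k*f .
\end{equation}
Convolution with $g_k$ gains one derivative, so $f$ and $v$ are smooth.

\subsection{A growing mode}

\begin{lemma}\label{l:mode}
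There is a profile, with $\Theta'$ supported in $(-1,1)$, such that $L_k$ has an eigenvalue with positive real part for some $k>0$.
\end{lemma}

\begin{proof}
Let $m$ be a smooth even probability density supported in $I$. For small $\tau>0$ we set
\[
\Theta'(a)=\sum_{j=1}^2\frac{\mu_j}\tau\,m\Big(\frac{a-a_j}\tau\Big),\qquad(\mu_1,\mu_2)=(2,-1),\qquad(a_1,a_2)=(\tfrac14,\tfrac12).
\]
This defines a centered profile. Let $k=8e^{-\gamma}$, where $\gamma$ is Euler's constant, so that $g_k(y)=-2\log(4|y|)+o(1)$ as $y\to0$. We have $L_k(\Theta'v)=ik\Theta'\mathcal Av$, where $\mathcal Av=Wv-g_k*(\Theta'v)$. It suffices to find an eigenvalue of $\mathcal A$ in the lower half-plane.

Writing $v_j(\alpha)=v(a_j+\tau\alpha)$, we regard $\mathcal A$ as an operator on $L^2(m)\oplus L^2(m)$. As $\tau\to0$, it differs by $o(1)$ in norm from the operator
\[
(\mathcal A_\tau v)_j=-2\mu_j\int\log(4\tau|\alpha-\beta|)\big(v_j(\alpha)-v_j(\beta)\big)m(\beta)\,d\beta-g_k(\tfrac14)\,\mu_{3-j}\int v_{3-j}\,m .
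\]
The pairs of constants and their orthogonal complement are both invariant under $\mathcal A_\tau$. On the complement, $\mathcal A_\tau$ is self-adjoint. On the constants it is a matrix independent of $\tau$, with eigenvalues $\pm i\sqrt2\,g_k(\frac14)\neq0$. Hence its resolvent is bounded, uniformly in $\tau$, on a small circle around $-i\sqrt2\,g_k(\frac14)$. For small $\tau$, the Riesz projection of $\mathcal A$ for this circle also has rank one.
\end{proof}

We fix this profile. The operator $L_k$ is bounded on the space of $H^m(\R)$ functions supported in $I$. There it is a compact perturbation of multiplication by $ikW$. Its spectrum in $\re\zeta>0$ thus consists of eigenvalues, and by \eqref{eigen} these do not depend on $m$. Let $s(k)$ be the largest real part of such an eigenvalue, or zero if there is none.

The $L^2$ energy estimate gives $s(k)\le2\pi\|\Theta'\|_{L^\infty}$. So $s_*=\sup_ks(k)$ is finite, and it is positive by Lemma~\ref{l:mode}. As $s$ is even, we can choose $k_0>0$ with $s_0=s(k_0)>s_*/2$. Fix $s_1\in(s_*,2s_0)$. By the spectral radius formula, on the spaces above we have
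\begin{equation}\label{semigroup}
\|e^{tL_k}\|_{H^m\to H^m}\lesssim_{k,m}e^{s_1t},\qquad t\ge0 .
\end{equation}

\subsection{Nonlinear growth}

We follow the scheme of \cite{Gre}, with period $2\pi/k_0$ in $x$. Let $f=\Theta'v$ be an eigenfunction of $L_{k_0}$ whose eigenvalue $\zeta$ has real part $s_0$. After a cutoff, $v\in C_c^\infty(-1,1)$. For small $\nu>0$ we take the data
\begin{equation}\label{data}
\vartheta(0)=\Theta\big(y+\nu\re(v(y)e^{ik_0x})\big)-\Theta(y)=\sum_{j=1}^N\nu^j\vartheta_j(0)+O_{H^3}(\nu^{N+1}).
\end{equation}
The Taylor coefficients $\vartheta_j(0)$ are trigonometric polynomials in $x$, with smooth coefficients supported in $I$. The same is true of the solutions to
\[
\D_t\vartheta_j=L\vartheta_j-\sum_{i=1}^{j-1}u[\vartheta_i]\cdot\nabla\vartheta_{j-i}.
\]
We have $\vartheta_1=\re(e^{\zeta t+ik_0x}f)$. Since $js_0>s_1$ for $j\ge2$, Duhamel's formula and \eqref{semigroup} give inductively $\|\vartheta_j\|_{H^m}\lesssim_{j,m}e^{js_0t}$ for all $m$.

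Let $\vartheta^{\rm app}=\sum_{j\le N}\nu^j\vartheta_j$, $E=\vartheta-\vartheta^{\rm app}$ and $Q(t)=\nu e^{s_0t}$. While $Q\le1$,
\[
E_t=LE-u[\vartheta]\cdot\nabla E-u[E]\cdot\nabla\vartheta^{\rm app}+O_{H^3}(Q^{N+1}).
\]
As long as $\|\vartheta^{\rm app}\|_{H^4}+\|E\|_{H^3}\le1$, the $H^3$ energy estimate gives
\[
\frac d{dt}\|E\|_{H^3}\le C_*\|E\|_{H^3}+C_NQ^{N+1},
\]
where $C_*$ does not depend on $N$. We choose $N\ge1$ with $(N+1)s_0>C_*$, and obtain $\|E\|_{H^3}\lesssim Q^{N+1}$. By continuity, the solution stays smooth and obeys this bound until $Q$ reaches any sufficiently small constant $Q_0$, independent of $\nu$. At that time,
\[
\|\vartheta_x\|_{L^\infty}\ge k_0\|f\|_{L^\infty}Q_0-CQ_0^2=:c,
\]
and $c>0$ if $Q_0$ is small.

Finally, we take $\delta=k_0/(2\pi n)$ with integers $n\to\infty$, so that \eqref{scale} is a solution on $\T\times\R$. We set $\nu=\exp(-\delta^{-1/2})$. By \eqref{data}, the initial data is a $\delta$-layer whose level function is the inverse of
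\[
y\mapsto y+\nu\re\big(v(y)e^{ik_0p_1/\delta}\big).
\]
Thus $\|\phi(0)-\phi^0\|_{C^m}\lesssim_m\nu\delta^{-m}\to0$ for every $m$. At the time $t_\delta=\delta s_0^{-1}\log(Q_0/\nu)=O(\delta^{1/2})$, we have $\|\D_1\theta\|_{L^\infty}\ge c\,\delta^{-1}$. This proves Theorem~\ref{t:unstable}. \qed

\end{document}
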